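\documentclass[10pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\db}{\bar\partial}
\newcommand{\fc}{\textup{\texttt{c}}}
\newcommand{\ff}{\textup{\texttt{f}}}
\newcommand{\fh}{\textup{\texttt{h}}}

\begin{document}

\title[Symplectic cohomologies and Lefschetz ranks]{Symplectic harmonicity, coeffective cohomologies and the realization of Lefschetz ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

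\maketitle

{\small\noindent{\sf Abstract}.- We find all the linear relations among the variations of the symplectically harmonic, generalized coeffective and filtered numbers of closed symplectic manifolds. These numbers are governed by the ranks of the Lefschetz maps, and we prove that the ranks given by any rational class $w$ with $w^n\neq0$ on a closed $2n$-manifold also occur on a closed symplectic one. More generally, given a finite connected complex $K$ and classes $w\in H^2(K;\Q)$, $z\in H_{2n}(K;\Q)$ with $\langle w^n,z\rangle>0$, a positive multiple of $z$ is represented by an $n$-connected map from a closed symplectic manifold whose symplectic class is the pull-back of $w$. As an application, the implications among the three notions of symplectic flexibility are settled in every dimension.}

\medskip

{\small\noindent{\sf Keywords:} {\it Harmonic, coeffective and filtered cohomologies, Lefschetz map, Donaldson hypersurface, overtwisted contact structure.}}

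\section{Introduction}

\noindent
Let $(M^{2n},\omega)$ be a symplectic manifold of finite type, that is, with finite Betti numbers $b_q$. Three families of numerical invariants are attached to it. The \emph{harmonic number} $h_q$ is the dimension of the space $H^q_{\rm hr}(M)$ of de Rham classes that have a symplectically harmonic representative in the sense of Brylinski~\cite{Br,Ma,Yan}. The \emph{generalized coeffective numbers} $\hat c_{n-k+1}$ and $c^{(k)}_q$ come from the complex of forms annihilated by $\omega^k$; they were defined by Ugarte and Villacampa~\cite{UV}, following Bouch\'e~\cite{B} for $k=1$. The \emph{filtered numbers} $\check c^{(k)}_q$ are the dimensions of the cohomology groups of Tsai, Tseng and Yau~\cite{TTY}, indexed as in~\cite{UV}.

The link between the first two families found in \cite[Theorem 4.4]{UV} is
\begin{equation}\label{UV}
h_{n-k+1}-h_{n+k+1}=\hat c_{n-k+1},\qquad 1\leq k\leq n.
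\end{equation}
A closed manifold is called \fh-, \fc- or \ff-\emph{flexible} when some harmonic, coeffective or filtered number, respectively, changes along a continuous family of symplectic forms. Ugarte and Villacampa used \eqref{UV} to compare these notions in dimensions $4$ and $6$. For $2n\geq8$ they showed that a \fc-flexible manifold is \ff-flexible or \fh-flexible, and they left open whether \fh-flexibility implies \ff-flexibility.

Our aim is to replace \eqref{UV} by the complete list of relations. Writing the list down takes only linear algebra. To prove it complete one needs closed symplectic manifolds on which multiplication by $[\omega]$ is prescribed, and most of the paper is devoted to their construction.

This is a cohomological version of Thurston's existence problem for symplectic structures~\cite{Th}. Among earlier results, Gompf~\cite{Go1} prescribed the fundamental group. Fine and Panov~\cite{FP} dominated every closed oriented manifold of even dimension by a symplectic one, without prescribing its symplectic class or its cohomology. Eliashberg and Murphy~\cite{EM} obtained symplectic forms with a conical singularity on many connected sums. In the negative direction, Milivojevi\'c~\cite{Mi} showed that for even $n$ there are closed $2n$-manifolds with a class $w$, $w^n\ne0$, whose cohomology algebra is not that of any closed symplectic manifold. We will see that every obstruction of this kind disappears once the cohomology of middle degree is allowed to grow.

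The contents of the paper are the following.

In Section~\ref{relations} we express each $h_q$ in terms of the ranks $r_{i,j}$ of the Lefschetz maps $H^i(M)\to H^j(M)$. Given the Betti numbers, the harmonic numbers carry the same information as the ranks with $i+j\in\{2n,2n+2\}$, the coeffective numbers as those with $i+j\geq2n+2$, and the filtered numbers as all the ranks (Theorem~\ref{ranks}). Relation~\eqref{UV} is the overlap of the first two ranges.

Section~\ref{caps} extends Donaldson's hypersurface theorem, with its Lefschetz property, to symplectic manifolds with concave boundary. In Section~\ref{cone} we use it to show that a manifold with a conical symplectic singularity is dominated by a closed symplectic manifold in the pulled-back class.

Section~\ref{realization} contains the main result, Theorem~\ref{main}: \emph{if $K$ is a finite connected complex and $w\in H^2(K;\Q)$, $z\in H_{2n}(K;\Q)$ satisfy $\langle w^n,z\rangle>0$, then there are a closed symplectic manifold $(M^{2n},\omega)$ and an $n$-connected map $f\colon M\to K$ with}
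$$
[\omega]=f^*w,\qquad f_*[M]\in\Q_{>0}\,z .
$$
The inequality is clearly necessary. It follows that the Lefschetz ranks of rational symplectic classes obey no restriction beyond those valid for all rational classes with $w^n\neq0$ on closed manifolds (Corollary~\ref{algebra}). We have no control on $b_n(M)$, so Thurston's problem itself is not solved here.

In Section~\ref{flex} we deduce that exactly $\binom n2$ ranks vary independently in dimension $2n$ (Theorem~\ref{independent}). We also prove that a closed manifold is \ff-flexible if and only if it is \fc-flexible or \fh-flexible, which answers the question in~\cite{UV}, and we find the dimensions in which each of the three resulting cases occurs (Theorem~\ref{classification}). In particular, the equivalence of \ff- and \fh-flexibility proved in~\cite{UV} for $2n\leq6$ fails in every higher dimension.

\section{Relations among the three cohomologies}\label{relations}

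\noindent
Let $(M^{2n},\omega)$ be of finite type, and let $L$ be the product with $[\omega]$ on the de Rham cohomology. For $j=i+2k$ with $k\geq0$ we put
$$
r_{i,j}=\operatorname{rank}\{L^k\colon H^i(M)\longrightarrow H^j(M)\}.
$$
Thus $r_{i,i}=b_i$, and $r_{i,j}=0$ if $i<0$ or $j>2n$. Taking dimensions in the long exact sequences of \cite[Sections 2 and 3]{UV} (see also \cite[Theorem 4.2]{TTY}) gives, for $1\leq k\leq n$,
\begin{equation}\label{cf}
\begin{aligned}
\hat c_{n-k+1}&=b_{n-k+1}-r_{n-k+1,n+k+1},\\
c^{(k)}_q&=b_q+b_{q+2k-1}-r_{q,q+2k}-r_{q-1,q+2k-1}&&(n-k+2\leq q\leq 2n),\\
\check c^{(k)}_q&=b_q+b_{q-2k+1}-r_{q-2k,q}-r_{q-2k+1,q+1}&&(0\leq q\leq2n+2k-1).
\end{aligned}
\end{equation}
The harmonic cohomology is given by the following recursion \cite{IRTU,Ym,Yan}, stated in \cite[Theorem 4.2]{UV}:
\begin{equation}\label{rec}
H^q_{\rm hr}=\ker\big(L^{n-q+1}|_{H^q}\big)+L(H^{q-2}_{\rm hr}),\qquad
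H^{2n-q}_{\rm hr}=L^{n-q}(H^q_{\rm hr}),\qquad q\leq n.
\end{equation}

Choose a homogeneous Jordan basis of $H^*(M)$ for $L$. A Jordan chain that starts in degree $a$ and ends in degree $b$ will be called a \emph{string} $[a,b]$, so that $r_{i,j}$ counts the strings having elements in both degrees $i$ and $j$. The description of $H^*_{\rm hr}$ by strings in the next proof is in substance Mathieu's~\cite{Ma}.

\begin{theorem}\label{ranks}
Let $(M^{2n},\omega)$ be of finite type. For $0\leq k\leq n$,
\begin{equation}\label{h}
\begin{aligned}
h_{n+k}&=\sum_{s\geq0}\big(r_{n-k-2s,\,n+k+2s}-r_{n-k-2s,\,n+k+2s+2}\big),\\
h_{n-k}&=h_{n+k}+b_{n-k}-r_{n-k,n+k}.
\end{aligned}
\end{equation}
Once the Betti numbers are given, the following collections determine each other:
\begin{enumerate}
\item[{\rm (i)}] the harmonic numbers, and the $r_{i,j}$ with $i+j\in\{2n,2n+2\}$;
\item[{\rm (ii)}] the generalized coeffective numbers, and the $r_{i,j}$ with $i+j\geq2n+2$;
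\item[{\rm (iii)}] the filtered numbers, and all the $r_{i,j}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We claim that $H^*_{\rm hr}$ is spanned by the strings with $a+b\leq2n$. For $q\leq n$, the kernel in \eqref{rec} is spanned by the elements of degree $q$ in the strings with $b\leq2n-q$. These strings satisfy $a+b\leq 2n$, and they include all those with $a=q$ and $a+b\leq2n$. By induction, the second summand supplies the strings with $a<q$ and $a+b\leq2n$. This proves the claim in degrees $\leq n$. A string with $a+b\leq2n$ that passes through degree $2n-q$ also passes through degree $q$, so the claim holds in the other degrees.

For $b\geq n$, the number of strings that end in degree $b$ and have $a+b\leq 2n$ is $r_{2n-b,b}-r_{2n-b,b+2}$. Summing over $b=n+k+2s$ gives the first formula. The $b_{n-k}-r_{n-k,n+k}$ strings that pass through degree $n-k$ and do not reach degree $n+k$ all have $a+b<2n$, which gives the second.

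Conversely, the second formula recovers $r_{n-k,n+k}$, and then $h_{n+k}-h_{n+k+2}$ recovers $r_{n-k,n+k+2}$. This proves (i). For fixed $k$, the first two lines of \eqref{cf} form a triangular system in the $r_{q,q+2k}$ with $q\geq n-k+1$, and the third line is a triangular system in all the $r_{q,q+2k}$. This proves (ii) and (iii).
\end{proof}

If $M$ is closed and connected, then $r_{0,2k}=1$ for $k\leq n$, and Poincar\'e duality gives
\begin{equation}\label{dual}
r_{i,j}=r_{2n-j,2n-i}.
\end{equation}
Hence all the numbers above are affine functions of the Betti numbers and of the $\binom n2$ ranks indexed by
$$
I_n=\{(i,j)\mid 1\leq i<j,\ \ j-i\ \text{even},\ \ i+j\leq2n\}.
$$

\section{Symplectic hypersurfaces of caps}\label{caps}

\noindent
A map is called $m$-connected if it is bijective on $\pi_q$ for $q<m$ and surjective on $\pi_m$. The Liouville field of a primitive $\lambda$ of a symplectic form $\omega$ is the field $v$ with $\iota_v\omega=\lambda$. A non-degenerate $2$-form will always be used to regard the tangent bundle as a complex bundle.

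\begin{definition}
A \emph{cap} is a compact symplectic manifold $(X,\omega)$ with a Hermitian line bundle $\cL$, a unitary connection of curvature $-2\pi i\omega$, and a unit section $e$ of $\cL$ near $\partial X$, subject to the following condition: if $\nabla e=-2\pi i\lambda\otimes e$, then the Liouville field of $\lambda$ points into $X$ along $\partial X$.
\end{definition}

A unitary connection on a line bundle has an \emph{angular form} $A$, defined off the zero section by $\nabla(x/|x|)=2\pi iA\otimes x/|x|$, where $x$ is the tautological section. The form $|x|^2A$ is smooth on the whole total space.

\begin{remark}\label{polar}
Our caps will arise as follows. Let $\sigma$ be a transverse section of $\cL$ without zeros on $\partial X$. Let $\lambda$ be a primitive of $\omega$ off $\sigma^{-1}(0)$, with inward Liouville field along $\partial X$, such that $\lambda+\sigma^*A$ extends smoothly to $X$ for some angular form $A$. Then $e=\sigma/|\sigma|$ and $\nabla e=-2\pi i\lambda\otimes e$ make $X$ a cap. We call $\sigma^{-1}(0)$ its \emph{polar set}; it need not be symplectic.
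\end{remark}

\begin{example}\label{disc}
If $\cL\to D$ has curvature $-2\pi i\omega$ with $\omega$ symplectic, then the open unit disc bundle carries the symplectic form
$$
d(-uA)=u\,\omega+d|x|^2\wedge A,\qquad u=1-|x|^2.
$$
The Liouville field of $-uA$ is $u\partial_u$. For closed $D$, the domain $N(D)=\{u\geq1/2\}$ is therefore a cap with polar set $D$.
\end{example}

Versions of Donaldson's theorem~\cite{Do} were obtained by Presas~\cite{Pr} for convex boundaries, and by Mark and Tosun \cite[Theorem 1.12]{MT} for complements of Weinstein domains in closed manifolds. Here the boundary will usually be overtwisted. In geometric terms, we close up a Donaldson hypersurface with a page of a Giroux--Mohsen open book~\cite{Gi}.

\begin{theorem}\label{donaldson}
Let $X$ be a cap of dimension $2m\geq4$. There is a compatible almost complex structure $J$ such that, for all large $k$, the bundle $\cL^k$ has a section $s$ with $s=e^k$ near $\partial X$ and $|\db s|<|\partial s|$ along $M=s^{-1}(0)$, for which the inclusion $M\subset X$ is $(m-1)$-connected.

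In particular $M$ is a closed symplectic submanifold with normal bundle $\cL^k$. In the situation of Remark~\ref{polar}, it is homologous to $k$ times the polar set.
\end{theorem}

\begin{proof}
The Liouville flow gives a collar $[1,1+3\delta]\times\partial X$ on which $\lambda=\rho\alpha$, where $\rho$ is the first coordinate and $\alpha$ is a contact form. Extend all the data to the open manifold $X^\circ$ obtained by adding $(0,1)\times\partial X$. Choose $J$ so that, for $\rho\leq1+3\delta$, it preserves $\zeta=\ker d\rho\cap\ker\alpha$ and sends $\rho\partial_\rho$ to the Reeb field. Put $\rho_0=1+\delta$. Norms refer to the metric $k\omega(\cdot,J\cdot)$, and constants do not depend on $k$.

A sequence of sections $s'$ of $\cL^k$ is \emph{asymptotically holomorphic} if
$$
|s'|+|\nabla s'|+|\nabla^2s'|\leq C,\qquad |\db s'|+|\nabla\db s'|\leq Ck^{-1/2}.
$$
We use Mohsen's relative form of Donaldson's transversality theorem \cite[Sections 1 and 2.2]{Mo}. It states that, given a compact submanifold $Y$ of $X^\circ$, one can add to such a sequence another one with arbitrarily small constant $C$, so that $\max(|s'|,|\nabla s'|_{TY}|)$ has a positive lower bound on $Y$ for all large $k$. If $Y$ is a real hypersurface, $TY$ can be replaced by $TY\cap JTY$.

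Apply it first to $X$ and then to $\{\rho=\rho_0\}$. (To work with closed submanifolds only, replace $X$ by a double of $X$ in $X^\circ\times\mathbb C$ containing $X\times\{0\}$, and restrict the sections.) By the bound on $\nabla^2s'$, the second estimate persists up to a fixed distance from the hypersurface. So there are $\varepsilon,c>0$ with
\begin{equation}\label{transv}
\begin{aligned}
&\max(|s'|,|\nabla s'|)\geq\varepsilon&&\text{on }X,\\
&\max(|s'|,|\nabla s'|_\zeta|)\geq\varepsilon&&\text{on }S=\{|\rho-\rho_0|\leq ck^{-1/2}\}.
\end{aligned}
\end{equation}

On the collar let $s''=\exp(-2\pi k(\rho-\rho_0))\,e^k$. Then $\nabla s''=-2\pi k(d\rho+i\lambda)\otimes s''$, so
$$
\db s''=0,\qquad\nabla s''|_\zeta=0,\qquad|\nabla s''|\geq c'k^{1/2}|s''|.
$$
Put $s=s'+\chi(\rho)s''$, where $\chi=1$ for $\rho\leq1+2\delta$ and $\chi=0$ near $1+3\delta$. Since $s''$ is exponentially small where $d\chi\ne0$, we have $|\db s|+|\nabla\db s|=O(k^{-1/2})$. We claim that, for large $k$,
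\begin{equation}\label{claim}
\max(|s|,|\nabla s|)\geq\varepsilon/2\quad\text{on }X.
\end{equation}
On the inner side of $S$, the section $\chi s''$ and its derivative tend uniformly to zero, and \eqref{transv} applies. Between $S$ and $\partial X$ we have $|s|\geq\exp(2\pi c\sqrt k)-C$. Finally, take a point of $S$ where $|\nabla s|<\varepsilon/2$. Since $\nabla s'|_\zeta=\nabla s|_\zeta$, we get $|s'|\geq\varepsilon$. Moreover $|\nabla s''|\leq C+\varepsilon$, so $|s''|=O(k^{-1/2})$ and $|s|\geq\varepsilon/2$. This proves \eqref{claim}, and hence $|\db s|<|\partial s|$ along $M$.

For the connectivity we follow Donaldson. On $X\setminus M$ put $\varphi=-\log|s|$ and write $\nabla s/s=-d\varphi+i\gamma$. Then $d\gamma=-2\pi k\omega$ and
$$
2\operatorname{Im}(\db s/s)=\gamma-d\varphi\circ J .
$$
At a critical point of $\varphi$ this gives $|\nabla s|=O(|\db s|)=O(k^{-1/2})$. So $|s|\geq\varepsilon/2$ there by \eqref{claim}, and $|d(\db s/s)|=O(k^{-1/2})$. The Hessian $H$ of $\varphi$ at that point therefore satisfies
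$$
H(v,v)+H(Jv,Jv)=-d(d\varphi\circ J)(v,Jv)=\big(2\pi+O(k^{-1/2})\big)|v|^2 .
$$
A subspace on which $H\leq0$ thus contains no complex line, and has dimension at most $m$. Hence, after a $C^2$-small perturbation, the critical points of $|s|^2$ outside $M$ are non-degenerate of index $\geq m$. The gradient of $|s|^2$ points outwards along $\partial X$, because $s''$ dominates there. So $X$ is obtained up to homotopy from $M$ by attaching cells of dimension $\geq m$.

Lastly, $\operatorname{Re}(s/e^k)>0$ near $\partial X$, so we may interpolate there between $s$ and $e^k$ without creating zeros. The sections $s$ and $\sigma^k$ then agree near $\partial X$ up to a positive factor, and so have homologous zero cycles.
\end{proof}

\section{Removal of a conical singularity}\label{cone}

\noindent
A \emph{Liouville cobordism} is a compact exact symplectic manifold $(Q,d\lambda)$ whose Liouville field points inwards along $\partial_-Q$ and outwards along $\partial_+Q$. A non-degenerate $2$-form induces an almost contact structure on every cooriented hypersurface. We will use the following three results.

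\begin{enumerate}
\item[(F1)] (\cite[Theorems 1.1 and 1.2]{BEM}; \cite{El} in dimension $3$.) Let $C$ be a closed subset of an odd-dimensional manifold, with connected complement. An almost contact structure that is contact near $C$ is homotopic rel $C$ to a contact structure, which can be taken overtwisted in any given ball outside $C$. A path of almost contact structures, constant near $C$, whose ends are contact and overtwisted outside $C$, is homotopic rel $C$ and rel ends to a path of contact structures.

\item[(F2)] (\cite[Theorem 1.1]{EM}.) Let $Q$ be a connected cobordism of dimension $\geq4$ between non-empty contact manifolds, with a non-degenerate $2$-form $\eta$ compatible with them. Suppose that a component of $\partial_-Q$ is overtwisted and, if $\dim Q=4$, that a component of $\partial_+Q$ is too. Then $\eta$ is homotopic rel boundary to the form of a Liouville cobordism between the given contact structures.

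\item[(F3)] (\cite[Theorem 13.1]{CE} and its proof.) Let $(Q^{2m},\eta)$ be a cobordism with a non-degenerate $2$-form, $m\geq 3$, built on a compatible contact manifold $\partial_-Q$ with handles of index $<m$. Then $\eta$ is homotopic rel $\partial_-Q$ to the form of a Liouville cobordism. The handles are attached along isotropic spheres $C^0$-close to the given ones, so nothing changes over a closed set that these avoid.
\end{enumerate}

Here and below, homotopies rel boundary are understood up to positive conformal factors. We first derive a relative statement.

\begin{lemma}\label{relative}
Let $Q$ be a cobordism of dimension $2m\geq6$ with a non-degenerate $2$-form $\eta$. Let $\alpha_+$ be a contact form on $\partial_+Q$ and $C\subset\partial_+Q$ a compact domain. Suppose that $Q$ contains a product $I\times C$ joining its two ends, that $\partial_\pm Q\setminus C$ are connected, and that $Q$ is built on $\partial_-Q$ with handles of index $<m$ away from $I\times C$. Suppose also that $\eta=d(r\alpha_+)$ near $\partial_+Q\cup(I\times C)$, where $r>0$ is the coordinate of $I$ and of a collar of $\partial_+Q$.

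Then $Q$ has a Liouville cobordism structure $\lambda$, with $d\lambda$ homotopic to $\eta$ rel $\partial_+Q$, such that $\lambda=r\alpha_+$ near $\partial_+Q\cup(I\times C)$ after a reparametrization of $r$.
\end{lemma}

\begin{proof}
By (F1), give $\partial_-Q$ a contact structure that is overtwisted in a ball away from $C$ and from the attaching spheres. By (F3), $Q$ becomes a Liouville cobordism $Q_1$, trivial over $C$, whose upper contact structure $\xi'$ is overtwisted outside $C$. The homotopy of $\eta$ gives a path $\gamma_1$ of almost contact structures from $\xi'$ to $\ker\alpha_+$, constant near $C$.

By (F2) there is a Liouville structure on $[0,1]\times S^{2m-1}$ from an overtwisted sphere to the standard one. Its flow expands volume, so every open subset of the lower boundary contains a point whose trajectory reaches the upper one. Take such a point away from an overtwisted disc. Nearby trajectories form a piece of the symplectization of a Darboux ball. Along this tube we take the contact connected sum with the trivial cobordism over $\partial_+Q$, at a point outside $C$. We get a Liouville structure $Q_3$ on $[0,1]\times\partial_+Q$, trivial over $C$, from a structure $\xi''$ overtwisted outside $C$ to $\ker\alpha_+$. It defines a path $\gamma_3$ of almost contact structures.

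By (F1), the path $\gamma_1$ followed by the reverse of $\gamma_3$ is homotopic to a path of contact structures $\ker\alpha_t$ from $\xi'$ to $\xi''$, with $\alpha_t$ constant near $C$. For large $N$, the form $e^{Nt}\alpha_t$ defines a Liouville cobordism $Q_2$. Stack $Q_1$, $Q_2$ and $Q_3$, rescaling them and inserting pieces of symplectizations as needed. The choice of $\alpha_t$ gives the required homotopy class.
\end{proof}

Let $T=\R^2/\sqrt2\,\Z^2$, with coordinates $q=(q_1,q_2)$ and area form $\nu=dq_1\wedge dq_2$. Near the origin put
$$
u=\tfrac\pi2|q|^2,\qquad\beta=\tfrac12(q_1dq_2-q_2dq_1),\qquad B_c=\{u<c\}.
$$
The torus $T$ has area $2$, and $B_{1/2}$ is an embedded disc of area $1$.

By the theorem of Giroux and Mohsen~\cite{Gi}, every cooriented contact structure on a closed manifold has a contact form adapted to an open book. The next lemma fills in the product of a symplectic cone with a punctured torus. It rests on Bourgeois's contact form~\cite{Bo}, whose relation to product symplectic forms was observed in~\cite{MNW}.

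\begin{lemma}\label{filling}
Let $n\geq2$ and write $\R^{2n}\setminus\{0\}=(0,\infty)\times Y$, with $Y=S^{2n-1}$ and radial coordinate $r$. Let $\alpha$ be a contact form on $Y$ adapted to an open book, and let $\eta$ be a non-degenerate $2$-form on $\R^{2n}$ equal to $d(r\alpha)$ for $r\geq1$. Then there are $R>1$, $\epsilon>0$, an open set $G$ with smooth boundary satisfying $\R^{2n}\times B_\epsilon\subset G\subset\R^{2n}\times B_{1/3}$, and a $1$-form $\mu$ on $F=(\R^{2n}\times T)\setminus G$, such that:
\begin{enumerate}
\item[{\rm (i)}] for $r\geq R$ one has $\mu=r\alpha$ and $G=\{u<\epsilon\}$;
\item[{\rm (ii)}] $d\mu+\nu$ is symplectic, and homotopic to $\eta+\nu$ through non-degenerate forms rel $\{r\geq R\}$;
\item[{\rm (iii)}] the Liouville field of $\mu+\beta$ points into $F$ along $\partial F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta$ be the fibration of the open book and $\varrho$ the radial coordinate around the binding. Put $\phi_1+i\phi_2=g_0(\varrho)e^{i\vartheta}$, where $g_0$ is non-decreasing, equal to $\varrho$ near $0$, and constant outside a thin neighbourhood of the binding. With $\mathrm{vol}=\alpha\wedge d\alpha^{n-1}$, define functions $a_1,a_2$ on $Y$ by
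$$
d\alpha^{n-1}\wedge(\phi_1d\phi_2-\phi_2d\phi_1)=a_1\mathrm{vol},\qquad
(n-1)\,\alpha\wedge d\alpha^{n-2}\wedge d\phi_1\wedge d\phi_2=a_2\mathrm{vol}.
$$
Since $d\alpha$ is symplectic on the pages, $a_1>0$ off the binding. Since $\alpha$ is a positive contact form on the binding, $a_2\geq0$ everywhere and $a_2>0$ on the binding. Put $\gamma=\phi_1dq_1-\phi_2dq_2$. For a function $\psi(r)$ and a constant $t$, expansion gives
\begin{equation}\label{volume}
\big(d(r\alpha+\psi\gamma)+t\nu\big)^{n+1}
=n(n+1)r^{n-1}\Big(t+\psi\psi'a_1+\frac{\psi^2}{r}a_2\Big)\,dr\wedge\mathrm{vol}\wedge\nu .
\end{equation}
So $\alpha_+=\alpha+\gamma$ is a contact form on $Y\times T$, and the forms $d(r\alpha+sr\gamma)+t\nu$ are symplectic for $(s,t)\in[0,1]^2\setminus\{(0,0)\}$.

\smallskip
\emph{The inner part.} Follow the path $(0,1)\to(1,1)\to(1,0)$ of these forms as $r$ goes from $1$ to $2$. This turns $\eta+\nu$ into a non-degenerate form equal to $d(r\alpha_+)$ for $r\geq2$. Let $G_0$ be $\{r<3\}\times B_{1/4}$ with its corner rounded, and let $Q=(\{r\leq4\}\times T)\setminus G_0$. The handle decomposition of $T$ shows that $Q$ is built on the sphere $\partial G_0$ with handles of indices $1,1,2$, away from $[3,4]\times C$, where $C=Y\times\overline B_{1/8}$. Lemma~\ref{relative} gives a Liouville form $\lambda$ on $Q$.

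Let $\mu=N\lambda$ on $Q$. For large $N$, the form $d\mu+t\nu$ is symplectic for $t\in[0,1]$, and the Liouville field of $\mu+\beta$ points out of $G_0$ along $\partial G_0$. After a radial diffeomorphism of $\R^{2n}$, the levels $3$ and $4$ become levels $r_0<r_1$, and $\mu=r\alpha_+$ near $\{r=r_1\}$ and on $[r_0,r_1]\times C$.

\smallskip
\emph{The outer part.} Choose $R$ and $\psi\geq0$ such that $\psi=r$ for $r\leq r_1$, $\psi=0$ for $r\geq R-1$, and $\psi\psi'\max a_1>-1$. This is possible for large $R$. Let $\ell$ be a function on $Y\times T$ equal to $\phi_1q_1-\phi_2q_2$ near $q=0$. For $r\geq r_1$ put
$$
\mu=r\alpha+\psi\gamma+d\big((r\psi'-\psi)\ell\big).
$$
By \eqref{volume}, $d\mu+\nu$ is symplectic, and it remains so when $\psi$ is replaced by $s\psi$ with $s\in[0,1]$. The homotopy in (ii) is obtained by using that of Lemma~\ref{relative} on $Q$, then undoing the segment $(1,1)\to(1,0)$, and finally letting $s$ decrease to $0$.

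\smallskip
\emph{The boundary.} Let $v$ be the Liouville field of $\mu+\beta$. At the points with $q=0$ and $r\geq r_0$,
$$
\mu+\beta=r\alpha+r\psi'\gamma=\iota_{r\partial_r}(d\mu+\nu),
$$
so $v=r\partial_r$ there. In particular $v$ is tangent to $\{q=0\}$. Hence, for some constant $C_0$, we have $|v(u)|\leq C_0u$ and $v(r)\geq r/2$ when $r_0\leq r\leq R$ and $u$ is small. For $r\geq R-1$ we have $v(u)=u$ and $v(r)=r$.

Take a non-decreasing function $g(r)$ with $rg'>2C_0$ on $[r_0,R-1]$ and $g=0$ for $r\geq R$. Then $v(e^gu)>0$ for $r\geq r_0$ and small $u>0$. For small $\epsilon$, the field $v$ therefore points out of
$$
G_0\cup\{r\geq r_0,\ e^{g}u<\epsilon\}
$$
along both faces of its boundary. Rounding the corner between them gives $G$.
\end{proof}

As in~\cite{FP}, the dominating manifold in the next theorem is a Donaldson hypersurface in a space lying over $Z$. Here that space is a family of punctured elliptic curves.

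\begin{theorem}\label{removal}
Let $Z$ be a closed connected manifold of dimension $2n\geq4$ with a non-degenerate $2$-form and a line bundle $\cL$. Suppose that, with this form and this bundle, the complement $X$ of an open ball is a cap. Then there are a closed symplectic manifold $(M^{2n},\omega)$, a map $p\colon M\to Z$ and integers $k,l>0$ such that $p_*[M]=2k[Z]$, $[\omega]=p^*c_1(\cL)$ and
$$
TM\oplus p^*(\cL^{6l}\oplus\cL^{2kl})\cong p^*(TZ\oplus\cL^{2l}\oplus\cL^{3l}).
$$
\end{theorem}

\begin{proof}
Let $X^\circ$ be $X$ with its negative end attached, and $Y=\partial X$. Choose a contact form $\alpha$ on $Y$ adapted to an open book, so small that the region $\{0<\rho\leq1\}$ where $\lambda=\rho\alpha$ lies outside $X$. The section $e$ trivializes $\cL$ on the end, and it extends over the ball. The given form on the ball yields, up to homotopy, a form $\eta$ as in Lemma~\ref{filling}. Fix $R,\epsilon,F,\mu$ as in that lemma.

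Now choose $l$ so large that $2l\epsilon>R+1$ and that Theorem~\ref{donaldson} provides a section $s$ of $\cL^{6l}$ over $X$. Extend $s$ by $1$ over the end.

\smallskip
\emph{Step 1: a disc bundle.} Give the part $\{u\geq\epsilon\}$ of the disc bundle of $\cL^{2l}\to X^\circ$ the form $d(-uA)$ of Example~\ref{disc}. Over the end write $x=|x|e^{2\pi i\theta}$. Then
$$
-uA=r\alpha-u\,d\theta,\qquad r=2l\,u\rho .
$$
By the choice of $l$, the region $\{r\leq R+1\}$ is the symplectic product of a piece of the symplectization of $Y$ with the disc $\mathbb D=\{|x|^2\leq1-\epsilon\}$. Replace it by $\{r\leq R+1\}\times\mathbb D\subset\R^{2n}\times\mathbb D$, with the form $\eta+d|x|^2\wedge d\theta$.

We obtain a compact manifold $U$ with a non-degenerate form $\Omega$, which is closed except on $\{r<1\}$. The zero section is a copy of $Z$ and a deformation retract of $U$. Omitting pull-backs, $TU\cong TZ\oplus\cL^{2l}$.

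\smallskip
\emph{Step 2: a branched cover.} For small $\delta>0$ consider the section $\Phi=x^3+\delta s$ of $\cL^{6l}$ over $U$. Its zero set $\Delta$ lies in $\{|x|\leq C\delta^{1/3}\}$. Over $X$, use the almost complex structure given by $J$ on the horizontal spaces and by $i$ on the fibres. Then
$$
\db\Phi=\delta\,\db s,\qquad\partial\Phi=3x^2\nabla x+\delta\,\partial s,
$$
and the last two terms are orthogonal. Near $s^{-1}(0)$ we have $|\db s|<|\partial s|$. On the rest of $\Delta$ we have $|x|^2\geq c\,\delta^{2/3}$. So $|\db\Phi|<|\partial\Phi|$ along this part of $\Delta$ when $\delta$ is small. Away from $X$, the set $\Delta$ consists of three sheets on which $x$ is constant. Thus $\Phi$ is transverse to zero, and $\Omega$ is non-degenerate on $\Delta$ and induces its orientation as a zero set.

Let $\widetilde U=\{y\in\cL^{3l}\mid y^2=\Phi\}$, with projection $\pi$ to $U$. We use the usual form on a branched cover~\cite{Go2}. If a $2$-form $\tau$ is positive on the $y$-lines along $\{y=0\}$, then
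$$
(\pi^*\Omega+\kappa\tau)^{n+1}=\pi^*\Omega^{n+1}+(n+1)\kappa\,\pi^*\Omega^n\wedge\tau+O(\kappa^2)
$$
is positive for small $\kappa>0$. Indeed, the first term is non-negative and vanishes only on $\{y=0\}$, where the second is positive.

Such forms $\tau$ make up a convex set, so the resulting complex bundle $T\widetilde U$ does not depend on $\tau$. To compute it, take for $\tau$ the fibrewise area form defined by a connection. Then $\Omega+\kappa\tau$ is non-degenerate on the total space of $\cL^{3l}$, and $T\widetilde U$ is a symplectic subbundle with normal bundle $\cL^{6l}$. Hence
\begin{equation}\label{tangent}
T\widetilde U\oplus\cL^{6l}\cong TZ\oplus\cL^{2l}\oplus\cL^{3l}.
\end{equation}
From now on we take $\tau=d\tau_0$ with $\tau_0=\chi(|y|)|y|^2A'$. Here $A'$ is the angular form of a connection that is trivial on $\{r\leq R+1\}$, and $\chi$ is a cut-off function equal to $1$ near $0$, chosen so that $\tau_0$ is supported in $\{u>1/2\}$.

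\smallskip
\emph{Step 3: a cap.} The part $\{r\leq R+1\}$ of $\widetilde U$ is the product of a ball with the surface $\Sigma=\{y^2=x^3+\delta,\ u\geq\epsilon\}$, which has genus one and one boundary circle. The form there is $\eta+d(-u\,d\theta+\kappa\tau_0)$.

On the annulus $\{u\leq1/2\}\subset\Sigma$ we have $\theta\in\R/2\Z$, and the map $q_1+iq_2=\sqrt{2u/\pi}\,e^{-\pi i\theta}$ takes $-u\,d\theta$ to $\beta$ and respects the two meanings of $u$. The rest of $\Sigma$ has area $1$, as does $T\setminus B_{1/2}$. By Moser's theorem the map extends to an area-preserving diffeomorphism $\Sigma\to T\setminus B_\epsilon$.

We may therefore replace this part of $\widetilde U$ by its subset $F\cap\{r\leq R+1\}$, with the form $d\mu+\nu$. This gives a compact symplectic manifold $\widehat X\subset\widetilde U$, for which \eqref{tangent} still holds by Lemma~\ref{filling}~(ii). The forms
$$
-uA+\kappa\tau_0\quad\text{outside }\{r<R\},\qquad\mu-u\,d\theta+\kappa\tau_0\quad\text{on }\{r\leq R+1\}
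$$
define a primitive off $\{x=0\}$. Its Liouville field points inwards along $\partial\widehat X$, by Example~\ref{disc} and Lemma~\ref{filling}~(iii). By Remark~\ref{polar} with $\sigma=x$, the manifold $\widehat X$ is a cap with line bundle $\cL^{2l}$. Its polar set $\{x=0,\ y^2=\delta s\}$ has degree $2$ over $Z$. It remains to apply Theorem~\ref{donaldson} to $\widehat X$ and to divide the symplectic form by $2l$.
\end{proof}

\section{Closed symplectic manifolds with prescribed Lefschetz ranks}\label{realization}

\noindent
We can now prove the realization theorem.

\begin{theorem}\label{main}
Let $K$ be a finite connected CW complex and $n\geq1$. Let $w\in H^2(K;\Q)$ and $z\in H_{2n}(K;\Q)$ satisfy $\langle w^n,z\rangle>0$. Then there are a closed connected symplectic manifold $(M^{2n},\omega)$ and an $n$-connected map $f\colon M\to K$ such that $[\omega]=f^*w$ and $f_*[M]$ is a positive multiple of $z$.
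\end{theorem}

After rescaling we may suppose that $w=c_1(\cL)$ for a Hermitian line bundle $\cL$ over $K$. Let $K'$ be its circle bundle and $K''$ its disc bundle. A \emph{symplectic cycle} will mean a closed symplectic manifold $(D,\omega)$, possibly disconnected, with a map $f\colon D\to K$ such that $[\omega]=f^*w$ and $TD$ is stably isomorphic to the pull-back of a complex vector bundle over $K$.

For such a cycle, $f^*\cL$ has a connection of curvature $-2\pi i\omega$. The cap $N(D)$ of Example~\ref{disc} then comes with a map $(N(D),\partial N(D))\to(K'',K')$, and its tangent bundle is stably the pull-back of a complex bundle $E$ over $K$. By an \emph{$E$-structure} on a manifold we mean a map to $K$ together with a stable isomorphism of the tangent bundle with the pull-back of $E$. We need three facts.

\begin{enumerate}
\item[(a)] By the Pontryagin--Thom construction, Serre's finiteness theorem and the Thom isomorphism, the fundamental class identifies the rational bordism groups of $E$-structures over $K$, $K'$ and $(K'',K')$ with rational homology.

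\item[(b)] Let $Q^{2m}$ have a stable complex structure that comes from an almost complex structure near a subcomplex $C$. There is a single obstruction to extending the latter over $Q$ compatibly, and it lies in $H^{2m}(Q,C;\Z)$. For closed connected $Q$, its value on $[Q]$ is $\pm\frac12(\chi(Q)-c_m[Q])$; see~\cite{Ka}.

\item[(c)] Let $Q$ be a Liouville cobordism with $\partial_+Q=\partial N(D)$, over which the map to $K'$ extends. After rescaling $Q$ and inserting a piece of symplectization, $N(D)\cup Q$ is a cap with line bundle pulled back from $\cL$ and with polar set $D$. Indeed, the map to $K'$ extends the tautological section without zeros, so Remark~\ref{polar} applies.
\end{enumerate}

\begin{proposition}\label{existence}
Under the hypotheses of Theorem~\ref{main}, a positive multiple of $z$ is represented by a symplectic cycle. If $n=1$, the map can be taken $1$-connected.
\end{proposition}

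\begin{proof}
For $n=1$, represent a positive multiple of $z$ by a connected surface. Add handles so that the map is onto on $\pi_1$ and the Euler characteristic is a multiple of $\deg f^*\cL>0$. Any area form of total area $\deg f^*\cL$ will do.

Let $n\geq2$. By induction, a positive multiple of $w\cap z$ is represented by a symplectic cycle $D^{2n-2}$. Put $N=N(D)$.

If $n=2$, we first enlarge $N$. In a Darboux ball of $\partial N$ take a Legendrian unknot stabilized once with each sign. Contact $(+1)$-surgery on it gives an overtwisted manifold, and a Liouville cobordism from that manifold to $\partial N$ \cite{DGS,Oz}. The cobordism has the homotopy type of $\partial N\vee S^2$. Its first Chern class evaluates on the sphere as the rotation number up to sign, which is $0$. So the map to $K'$ and the $E$-structure extend, compatibly with the complex structure, and we add this cobordism to $N$ by (c).

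Under the Thom isomorphism, the map $H_{2n}(K;\Q)\to H_{2n}(K'',K';\Q)$ is the cap product with $w$. Hence $(N,\partial N)$ represents the image of a positive multiple of $z$. By (a), after replacing $N$ by several copies of itself, it is bordant over $(K'',K')$ to a closed manifold representing a positive multiple of $z$. The boundary of such a bordism contains a closed manifold
$$
Z=N\cup W
$$
with an $E$-structure extending that of $N$, such that $W$ maps to $K'$ and $Z$ represents a positive multiple of $z$.

Since $K'$ is connected, we can make $W$ connected by interior connected sums. Further connected sums with $S^1\times S^{2n-1}$ or $S^2\times S^{2n-2}$, mapped to a point, change $\chi(Z)$ by $\mp2$ and leave $c_n[Z]$ fixed. As $H^{2n}(Z,N;\Z)\cong H^{2n}(Z;\Z)$, by (b) we may suppose that the symplectic form of $N$ extends to a non-degenerate form on $Z$ compatible with the $E$-structure.

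Remove a ball from $W$ and make the new boundary sphere overtwisted by (F1). By (F2), the rest of $W$ becomes a Liouville cobordism from this sphere to $\partial N$. By (c), the complement of the ball in $Z$ is a cap. Theorem~\ref{removal} now gives the required symplectic cycle.
\end{proof}

The second ingredient is a symplectic form of surgery below the middle dimension.

\begin{proposition}\label{surgery}
Let $n\geq2$ and $0\leq j<n$. If $f\colon D^{2n}\to K$ is a $j$-connected symplectic cycle, then a positive multiple of $f_*[D]$ is represented by a $(j+1)$-connected symplectic cycle.
\end{proposition}

\begin{proof}
Since $D$ and $K$ are finite complexes, $f$ extends to a $(j+1)$-connected map after finitely many $(j+1)$-cells are attached to $D$. Lift the map of each cell to $K'$. This lifts its attaching sphere to $P=\partial N(D)=f^*K'$.

Since $2j<\dim P=2n+1$, these spheres can be disjointly embedded, and framed in such a way that the map to $K'$ and the $E$-structure extend over the trace $Q$ of the surgeries on them \cite[Theorem 1.1]{Wa}. Up to homotopy, $X=N(D)\cup_PQ$ is $D$ with the chosen cells attached, so $X\to K$ is $(j+1)$-connected. In particular $X$ is connected. So is $Q$, because each component of $N(D)$ has connected boundary.

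We have $H^{2n+2}(Q,P;\Z)=0$. By (b), the symplectic form of $N(D)$ extends over $Q$ as a non-degenerate form compatible with the $E$-structure. Regard $P$ as $\partial_+Q$, and make the other boundary overtwisted by (F1). Since $\dim Q\geq6$, (F2) makes $Q$ a Liouville cobordism. By (c), $X$ is a cap with polar set $D$.

Theorem~\ref{donaldson} gives a closed symplectic $M\subset X$ homologous to $k[D]$, with $n$-connected inclusion and with $TM\oplus\cL^k\cong TX|_M$. This is the required cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{existence} settles the case $n=1$. For $n\geq2$ it gives a non-empty, hence $0$-connected, symplectic cycle, to which we apply Proposition~\ref{surgery} for $j=0,\ldots,n-1$.
\end{proof}

The ranks $r_{i,j}(Z,w)$ make sense for any space $Z$ with a class $w$ of degree two.

\begin{corollary}\label{algebra}
Let $n\geq2$. Let $Z$ be a closed connected oriented $2n$-manifold or, more generally, a finite connected complex whose rational cohomology satisfies Poincar\'e duality in dimension $2n$. Let $w\in H^2(Z;\Q)$ with $w^n\neq0$. Then there are a closed symplectic manifold $(M^{2n},\omega)$ and a map $f\colon M\to Z$, bijective on $\pi_1$ and injective in real cohomology, such that $[\omega]=f^*w$ and
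$$
H^*(M)=f^*H^*(Z)\oplus V,\qquad V\subset H^n(M),\qquad f^*H^{>0}(Z)\cdot V=0 .
$$
In particular $b_q(M)=b_q(Z)$ for $q\neq n$, and $r_{i,j}(M,f^*w')=r_{i,j}(Z,w')$ for all $i<j$ and all $w'\in H^2(Z;\R)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to $K=Z$. Since $f_*[M]\neq0$, duality shows that $f^*$ is injective. It is bijective in degrees $<n$, hence also in degrees $>n$ by a dimension count. Let $V$ be the orthogonal complement of $f^*H^n(Z)$ for the intersection form. If $v\in V$ and $x\in H^q(Z)$ with $q>0$, then $f^*x\cdot v$ pairs trivially with $H^{n-q}(M)=f^*H^{n-q}(Z)$, so it vanishes.
\end{proof}

\begin{remark}
For even $n$ the summand $V$ cannot be omitted, by~\cite{Mi}. Likewise, Theorem~\ref{main} becomes false if $f$ is required to be $(n+1)$-connected, since this would force $V=0$.
\end{remark}

\begin{example}
From $Z=\CP^5\,\#\,(S^2\times S^8)$ we get a simply connected closed symplectic $10$-manifold with $b_2=2$ and $b_4=1$. So the inequalities $b_q\leq b_{q+2}$ up to the middle degree, which are discussed in \cite[Section 4]{Mi} as a possible obstruction, do not hold in general.
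\end{example}

\section{Flexibility in arbitrary dimension}\label{flex}

\noindent
In this section manifolds are closed and connected. We first show that the relations of Section~\ref{relations} are complete.

\begin{theorem}\label{independent}
For each $(i,j)\in I_n$ there is a closed $2n$-manifold $M_{i,j}$, simply connected if $i\geq2$, with a continuous family of symplectic forms along which $r_{i,j}$ varies and all the other ranks indexed by $I_n$ are constant.

Consequently, a linear combination of harmonic, coeffective and filtered numbers is constant along all families on closed $2n$-manifolds if and only if \eqref{cf}, \eqref{h}, \eqref{dual} and $r_{0,2k}=1$ reduce it to an affine function of the Betti numbers.
\end{theorem}

\begin{proof}
Write $j=i+2k$ and put
$$
Z_{i,j}=\CP^n\,\#\,Z',\qquad Z'=S^i\times S^{2n-j}\times\CP^{k-1}\times S^2 .
$$
Let $a$, $v$ and $x$ be the generators of degree two of $\CP^n$, $\CP^{k-1}$ and the last factor, with $v=0$ if $k=1$. Put $w_t=a+v+tx$, so that $w_0^n=a^n\neq0$. Let $(M_{i,j},\omega)$ be given by Corollary~\ref{algebra} for $w_0$. If $\gamma$ is a closed form representing $f^*x$, then $\omega+t\gamma$ is symplectic for small $t$, and its ranks are those of $w_t$.

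Between degrees strictly between $0$ and $2n$, the ranks of a connected sum are the sums of those of its summands. As a module, $H^*(Z')$ consists of four copies of $\R[v,x]/(v^k,x^2)$, shifted by $0$, $i$, $2n-j$ and $2n-2k$. On this algebra, the strings of $v+tx$ are
$$
[0,2k-2],\ [2,2k]\quad\text{for }t=0,\qquad\qquad[0,2k],\ [2,2k-2]\quad\text{for }t\neq0,
$$
where the last string is absent if $k=1$. Only the rank from degree $0$ to degree $2k$ changes. In the first and last copies this rank involves degree $0$ or $2n$. In the other two it contributes to $r_{i,j}$ and to its dual $r_{2n-j,2n-i}$.
\end{proof}

Examples of the first two types below were already known in low dimensions \cite{Cho,IRTU,UV,Yan}.

\begin{theorem}\label{classification}
A closed $2n$-manifold is \ff-flexible if and only if it is \fc-flexible or \fh-flexible. Each of the three resulting types occurs precisely in the dimensions shown in Table~1.
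\end{theorem}

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}
\hline
Type & Closed manifolds & Simply connected ones\\
\hline
\fh-flexible, not \fc-flexible & $2n\geq4$ & $2n\geq6$\\
\fh-flexible and \fc-flexible & $2n\geq6$ & $2n\geq8$\\
\fc-flexible, not \fh-flexible & $2n\geq8$ & $2n\geq10$\\
\hline
\end{tabular}

\smallskip
{\bf Table 1.} The three types of \ff-flexible manifolds
\end{center}

\begin{proof}
Consider a family of symplectic forms and the ranks indexed by $I_n$. By Theorem~\ref{ranks} and \eqref{dual}:
\begin{itemize}
\item a harmonic number varies if and only if a rank with $i+j\in\{2n-2,2n\}$ varies;
\item a coeffective number varies if and only if a rank with $i+j\leq2n-2$ varies;
\item a filtered number varies if and only if some rank varies.
\end{itemize}
This proves the first assertion. It also shows that the three types require a varying rank with $i+j\leq2n$, $i+j\leq2n-2$ and $i+j\leq2n-4$, respectively. A varying rank has $i+j\geq4$, and $i+j\geq6$ if $b_1=0$. So the bounds in Table~1 are necessary.

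For the converse take $M=M_{i,i+2}$ with $i=n-1$, $n-2$ and $n-3$, respectively. The two columns of the table are the conditions $i\geq1$ and $i\geq2$. The family of Theorem~\ref{independent} shows that $M$ has the stated flexibilities. It remains to exclude the other one in the first and third cases.

If $n\leq3$, only the first case arises, and $M$ has dimension $4$ or is simply connected of dimension $6$. It is not \fc-flexible, by the bounds just proved.

Let $n\geq4$. Then every symplectic class on $M$ is $f^*w'$ for some $w'\in H^2(Z_{i,i+2};\R)$ with $(w')^n\neq0$. On $Z'=S^i\times S^{2n-i-2}\times S^2$ every class of degree two has zero cube, so $w'$ has a non-zero component on $\CP^n$. The contribution of $\CP^n$ to the ranks is therefore always the same. On $Z'$, the only non-zero Lefschetz maps between degrees strictly between $0$ and $2n$ are $H^i\to H^{i+2}$ and its dual. Hence all the ranks indexed by $I_n$, other than $r_{i,i+2}$, take the same value for every symplectic form on $M$. So $M$ is not \fc-flexible if $i=n-1$, and it is not \fh-flexible if $i=n-3$.
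\end{proof}

\end{document}
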